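\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{Linear spreading and the limit shape of sets advected by Ornstein--Uhlenbeck flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the image of a connected set under the flow of an incompressible Gaussian velocity field that is stationary in space and Ornstein--Uhlenbeck in time. Each trajectory of such a flow is diffusive. We prove that the diameter of the image nevertheless grows linearly, almost surely and in every dimension $d\ge2$, as conjectured by Carmona. In the plane, the image divided by time converges almost surely to a deterministic convex body. Results of this kind were previously known for fields that are white in time.
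\end{abstract}

\section{Introduction}

This paper concerns the flow $\phi_{s,t}$ of the random differential equation
\begin{equation}\label{ode}
\frac{d}{dt}\phi_{s,t}(x)=V(t,\phi_{s,t}(x)),\qquad \phi_{s,s}(x)=x\in\R^d ,
\end{equation}
and the image $K_t=\phi_{0,t}(K)$ of a compact connected set $K$. The velocity $V$ is a centered, stationary, incompressible Gaussian field whose Fourier modes are Ornstein--Uhlenbeck processes. One may think of $K_t$ as a patch of pollutant in a turbulent fluid. A single trajectory satisfies a central limit theorem \cite{CX,FK,KLO}, so most of the patch lies at distance of order $\sqrt t$ from the origin. The extent of the patch is decided by exceptional trajectories. The conjecture that $\diam K_t$ grows linearly goes back to Carmona and to the numerical study of Ornstein--Uhlenbeck flows in \cite{CC}; see also the introductions of \cite{CSS1,SS}.

The conjecture has been studied extensively for stochastic flows, in which $V$ is white in time. Cranston, Scheutzow and Steinsaltz proved a linear lower bound for isotropic Brownian flows \cite{CSS1} and a general linear upper bound \cite{CSS2}. Scheutzow and Steinsaltz \cite{SS} extended the lower bound to martingale fields and showed that the set can chase slowly moving balls. For spatially periodic planar stochastic flows, Dolgopyat, Kaloshin and Koralov \cite{DKK} proved that the swept region $\bigcup_{s\le t}K_s$ has a limit shape. Van Bargen \cite{vB} obtained a version in probability for planar isotropic Brownian flows. (The ``isotropic Ornstein--Uhlenbeck flows'' of \cite{DvB} are also white in time.) For fields with a positive correlation time, exponential stretching of curves and surfaces is known \cite{CGXM}. To our knowledge, neither a linear lower bound on the diameter nor a shape theorem has been proved for them.

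We prove the conjecture in every dimension $d\ge2$, with no isotropy or smallness assumption. In fact $K_t$ comes within distance $O(\log t)$ of every point of a ball of radius $c_0t$. For $d=2$ we prove that $K_t/t$ itself, and not only the swept region, converges almost surely to a convex body.

The lower bounds of \cite{CSS1,SS} are obtained by following two nearby points of the set and repeatedly keeping the one that is ahead. We use this idea too. When the field is white in time, the chosen point forgets how it was chosen. In our case it does not: the environment around it is biased by all the earlier choices and may be singular with respect to the stationary law. Moreover, the flow can amplify errors exponentially, so the memory cannot simply be truncated.

Our main tool is the analysis of the environment process by Gu, Komorowski and Ryzhik \cite{GKR}. They write each trajectory as a corrector plus a stochastic integral of the Malliavin derivative of the corrector, and deduce that two distant particles move as independent Brownian motions. We combine their argument with hypercontractivity of the environment process. This extends it to starting points that depend on the past of the field in an arbitrary way. A choice made once per time $\ell$ then gains an amount of order $\sqrt\ell$, while the bias costs $o(\sqrt\ell)$.

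For the shape theorem one has to join a fast trajectory in the past to a fast trajectory in the future. As in \cite{DKK}, the planar topology makes this possible. The argument there uses stable manifolds. We use instead that the forward image of one continuum and the backward image of another come close at many distant places, and that at each such place they cross with a positive conditional probability.

The results are stated in Section~\ref{s2}. Section~\ref{s3} collects the Gaussian estimates, and Section~\ref{s4} treats the environment process and the two-particle problem. Linear growth is proved in Section~\ref{s5} and the shape theorem in Section~\ref{s6}.

\section{Main results}\label{s2}

\subsection{The velocity field}

Let $d\ge2$, and let $V$ be a centered stationary Gaussian field on $\R^{1+d}$ with
\begin{equation}\label{cov}
\E[V_i(t,x)V_j(0,0)]=\int_{\R^d}e^{ik\cdot x}e^{-\alpha(k)|t|}\Big(\delta_{ij}-\frac{k_ik_j}{|k|^2}\Big)\sigma(k)\,dk .
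\end{equation}
The functions $\alpha,\sigma$ are even and continuous. We assume that $\sigma\ge0$ is compactly supported and not identically zero, and that $0<\alpha_*\le\alpha\le\alpha^*<\infty$. This is the class considered in \cite{GKR}. Almost surely, $V$ and all its spatial derivatives are continuous, $\nabla\cdot V=0$, and $V$ grows sublinearly in $x$. Hence \eqref{ode} defines volume preserving diffeomorphisms for all $s,t\in\R$.

A \emph{continuum} is a compact connected subset of $\R^d$ with more than one point. Spaces of continua carry the Hausdorff distance $d_H$. We write $B_r$ for the closed ball of radius $r$ centered at the origin.

\subsection{Linear growth}

\begin{theorem}\label{t1}
There are constants $c_0,C_0>0$ such that, for every continuum $K$, the following holds almost surely for all large $t$:
\[
K_t\subset B_{C_0t},\qquad \sup_{y\in B_{c_0t}}\dist(y,K_t)\le C_0\log t .
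\]
In particular,
\[
2c_0\le\liminf_{t\to\infty}\frac{\diam K_t}{t}\le\limsup_{t\to\infty}\frac{\diam K_t}{t}\le 2C_0\quad\text{a.s.}
\]
\end{theorem}

\subsection{The planar case}

\begin{theorem}\label{t2}
Let $d=2$. There is a deterministic compact convex set $\B=-\B$, with the origin in its interior, such that for every continuum $K$
\[
\lim_{t\to\infty}d_H(K_t/t,\B)=0\quad\text{a.s.}
\]
More precisely, for each $\eps\in(0,1)$ there is $C_\eps$ such that, almost surely for all large $t$,
\[
K_t\subset(1+\eps)t\B,\qquad \sup_{y\in(1-\eps)t\B}\dist(y,K_t)\le C_\eps\log t .
\]
\end{theorem}

It follows that the swept region has the same limit shape, and that $t^{-1}\diam K_t\to\diam\B$. If $\alpha$ and $\sigma$ are radial, then $\B$ is a disc.

Call a Lipschitz path $x(\cdot)$ a \emph{$\delta$-path} if $|\dot x(s)-V(s,x(s))|\le\delta$ for a.e.\ $s$. Let $K_t^\delta\supset K_t$ be the set of positions at time $t$ of the $\delta$-paths that start in $K$. This is the burnt region in the G-equation model of a flame with laminar speed $\delta$; see \cite{BIN}.

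\begin{corollary}\label{c1}
Let $d=2$. For every continuum $K$,
\[
\lim_{\delta\downarrow0}\ \limsup_{t\to\infty}\,d_H(K^\delta_t/t,\B)=0\quad\text{a.s.}
\]
\end{corollary}

Thus the speed of the flame has a positive limit as the laminar speed tends to zero.

\medskip\noindent{\bf Remark.} We do not prove a shape theorem for $d\ge3$. The step that is missing there is Proposition~\ref{cross}. Fields with finitely many Fourier modes are not covered by \eqref{cov}.

\section{Some preliminaries on the Gaussian field}\label{s3}

Constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on the law of $V$.

\subsection{The Markov property and hypercontractivity}

Put $V_t=V(t,\cdot)$, $\F_t=\sigma(V_s,\,s\le t)$ and $\tau_xw=w(x+\cdot)$. Let $\pi$ be the law of $V_0$ and $\|\cdot\|_p$ the $L^p$ norm. Let $H$ be the completion of the divergence free Schwartz fields in the norm $(\int|\hat\varphi|^2\sigma\,dk)^{1/2}$, and let $A$ be the Fourier multiplier $\alpha(k)$ on $H$.

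The process $V_t$ is Markov. Its semigroup $P_t$ is the second quantization of $e^{-tA}$ and commutes with the shifts \cite[Section 3]{GKR}. The spectral gap and Nelson's theorem \cite[Theorem 5.1]{J} give, for $p>1$,
\begin{equation}\label{hyp}
\|P_tF-\pi F\|_2\le e^{-\alpha_*t}\|F\|_2,\qquad \|P_tF\|_q\le\|F\|_p\quad\text{if } q-1=(p-1)e^{2\alpha_*t}.
\end{equation}
Using each bound for half of the time, we get
\begin{equation}\label{hyp2}
\|P_tF-\pi F\|_q\le e^{-\alpha_*t/2}\|F\|_2,\qquad q=e^{\alpha_*t}.
\end{equation}
The fields $-V(T-t,x)$ and $-V(t,-x)$ have the same law as $V$. By the first symmetry, every statement about the forward flow has a counterpart for the backward flow.

\begin{lemma}\label{prod}
Let $L_0=\alpha_*^{-1}\log3$. Suppose that $F_1,\dots,F_n\ge0$ depend only on the field in time intervals $[a_j,b_j]$ with $a_{j+1}-b_j\ge L_0$. Then $\E\prod_jF_j\le\prod_j\|F_j\|_2$.
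\end{lemma}

\begin{proof}
Let $G_j=\E[F_j\cdots F_n\mid\F_{a_j}]$, which is a function of $V_{a_j}$. By H\"older's inequality and \eqref{hyp},
\[
\|G_j\|_{4/3}\le\|F_j\|_2\,\big\|\E[G_{j+1}\mid\F_{b_j}]\big\|_4\le\|F_j\|_2\|G_{j+1}\|_{4/3}.
\]
Iterating this proves the lemma.
\end{proof}

\subsection{The Cameron--Martin space and the speed of trajectories}

The Cameron--Martin space $\mathcal H$ of $V$ consists of divergence free fields $u(t,x)$. Its squared norm is a constant multiple of
\[
\int|\hat u(\omega,k)|^2\,\frac{\omega^2+\alpha(k)^2}{\alpha(k)\sigma(k)}\,d\omega\,dk .
\]
Thus $\mathcal H$ embeds continuously into $H^1(\R;H^n(\R^d))$ for every $n$. For a bounded set $U$ define
\[
J_T(U)=\sup\int_0^T\Big(1+\sup_{|y-x(t)|\le1}\big(|V(t,y)|+|\nabla V(t,y)|\big)\Big)dt,
\]
where the outer supremum is over $1$-paths with $x(0)\in U$. The length of any such path on $[0,T]$ is at most $J_T(U)$. The next proof is a greedy lattice animal estimate, in the spirit of \cite{CGGK}.

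\begin{lemma}\label{speed}
There is $\Lambda\ge2$ such that, for $T,r\ge1$ and $s\ge\Lambda T$,
\[
\Pp(J_T(B_r)\ge s)\le Cr^de^{-cs^2/T}.
\]
\end{lemma}

\begin{proof}
It suffices to treat paths that start in one unit cube. Divide $\R^{1+d}$ into unit cells. For a cell $\mathsf c$, let $\xi_{\mathsf c}$ be one plus the supremum of $|V|+|\nabla V|$ over its spatial $1$-neighborhood. By the Sobolev embedding, $(\sum_{\mathsf c\in\mathsf A}\xi_{\mathsf c}^2)^{1/2}$ is Lipschitz in the directions of $\mathcal H$, with a constant that does not depend on the finite set $\mathsf A$. Its mean is at most $C|\mathsf A|^{1/2}$.

Suppose that the integral of $\xi$ along some path reaches $s$ by time $T$, and stop the path at that moment. Its duration and its length are at most $s$, so it visits a connected set $\mathsf A$ of at most $Cs$ cells. There are at most $e^{Cs}$ such sets. The times $t_{\mathsf c}$ spent in the cells satisfy $t_{\mathsf c}\le1$ and $\sum t_{\mathsf c}\le T$, so
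\[
s^2=\Big(\sum_{\mathsf A}\xi_{\mathsf c}t_{\mathsf c}\Big)^2\le T\sum_{\mathsf A}\xi_{\mathsf c}^2 .
\]
If $s/T$ is large, Gaussian concentration bounds the probability of this inequality by $e^{-cs^2/T}$ for each $\mathsf A$. A union bound finishes the proof once $\Lambda$ is large enough.
\end{proof}

By the Borel--Cantelli lemma, for any fixed $L,M>0$, almost surely for all large $n$,
\begin{equation}\label{interp}
\text{every $1$-path in $B_{Mn}$ at time $nL$ moves by at most $\log n$ during $[nL,(n+1)L]$.}
\end{equation}
We use this to pass from discrete to continuous time.

The next lemma shows that a path cannot collect many rare events.

\begin{lemma}\label{peierls}
Let $L\ge L_0$, $0<b\le L$ and $\theta\ge1/L$. Let $Y\ge0$ depend only on the field during $[0,L]$, with $\E e^{8\theta Y}\le2$. Let $Y_{n,z}$ be its translate by $(nL,bz)$, for $z\in\Z^d$. Call a sequence $z_0=0,z_1,\dots,z_{N-1}$ admissible if $b|z_{n+1}-z_n|\le4\Lambda L+Y_{n,z_n}$ for $n<N-1$. Then, for $s\ge0$,
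\[
\Pp\Big(\theta\sum_{n<N}Y_{n,z_n}\ge C_*N\log\frac{2L}b+s\ \text{ for some admissible sequence}\Big)\le e^{-s},
\]
where $C_*$ depends only on $d$ and $\Lambda$.
\end{lemma}

\begin{proof}
For a fixed sequence, separate the even and odd indices by the Cauchy--Schwarz inequality and apply Lemma~\ref{prod}. This gives $\E\exp(2\theta\sum_n Y_{n,z_n})\le2^N$. Along an admissible sequence,
\[
1\le\exp\big(4\Lambda+\theta Y_{n,z_n}-b|z_{n+1}-z_n|/L\big).
\]
Since $\sum_ze^{-b|z|/L}\le(CL/b)^d$, the probability in question is at most
\[
e^{-s}(2L/b)^{-C_*N}\big(2e^{4\Lambda}(CL/b)^d\big)^N .
\]
This is at most $e^{-s}$ if $C_*$ is large.
\end{proof}

\subsection{The field in a time slab}\label{slab}

Let $\mathcal G=\sigma(V_t,\,t\notin(0,1))$. On $[0,1]$ write $V=\bar V+\tilde V$, with $\bar V=\E[V\mid\mathcal G]$. Both fields are smooth, divergence free and stationary in $x$. The field $\bar V$ is a function of $(V_0,V_1)$, and $\tilde V$ is independent of $\mathcal G$. The covariance of $\tilde V$ is \eqref{cov} with $e^{-\alpha(k)|t|}$ replaced by the covariance of a scalar Ornstein--Uhlenbeck bridge. By the Riemann--Lebesgue lemma it tends to zero at large distances. Therefore $(\tau_{y_1}\tilde V,\dots,\tau_{y_N}\tilde V)$ converges in law, in the locally uniform topology, to $N$ independent copies of $\tilde V$ as $\min_{i\ne j}|y_i-y_j|\to\infty$.

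A \emph{test field} is a real divergence free field $\psi$ with $\hat\psi\in C_c^\infty(\{\sigma>0\}\setminus\{0\})$. For $\vartheta\in C_c^\infty(0,1)$, the field $\vartheta(t)\psi(x)$ belongs to $\mathcal H$ and vanishes outside the slab. Hence it belongs to the Cameron--Martin space of $\tilde V$.

Test fields approximate every smooth divergence free field uniformly on each ball. Indeed, suppose that a vector measure $\mu$ on a ball annihilates all test fields. Then $k_i\hat\mu_j=k_j\hat\mu_i$ on an open set, and so everywhere by analyticity. Thus $\mu$ is the gradient of a distribution, which can be taken to have compact support because $d\ge2$. So $\mu$ annihilates all smooth divergence free fields, and the claim follows from the Hahn--Banach theorem.

\begin{lemma}\label{support}
Let $\mathcal A$ be a compact set of affine maps with determinant one, and let $r,\eps>0$. There are $r',p>0$, a compact set $\mathcal M$, and finitely many open sets $O_i$ in the space $\mathcal X=L^1(0,1;C(B_{r'};\R^d))$, with the following properties.
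\begin{itemize}
\item[(i)] $\Pp(\bar V\in\mathcal M)\ge1-\eps$, and $\Pp(\tilde V\in O_i)\ge p$ for all $i$.
\item[(ii)] To each $(f,\bar V)\in\mathcal A\times\mathcal M$ one can measurably assign an index $i$ such that $\tilde V\in O_i$ implies $|\phi_{0,1}-f|\le1/100$ on $B_r$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose finitely many $f_j\in\mathcal A$ such that every $f\in\mathcal A$ is within $1/200$ of one of them on $B_r$. Each $f_j$ is the time one map of a smooth divergence free field $u_j$ that is affine in $x$. By Gronwall's inequality, there are $r',\delta>0$ such that $\|V-u_j\|_{\mathcal X}<2\delta$ implies $|\phi_{0,1}-f_j|\le1/200$ on $B_r$.

Let $\mathcal X_0$ be the closed span in $\mathcal X$ of the fields $\vartheta\psi$. It contains the $u_j$ and, almost surely, $\bar V$. It lies in the support of the law of $\tilde V$, since that support is the closure of the Cameron--Martin space \cite[Theorem 3.6.1]{Bo}. Choose a compact $\mathcal M\subset\mathcal X_0$ satisfying (i), and cover it by finitely many open $\delta$-balls centered at points $w_n\in\mathcal M$. For the $O_i$ take the open $\delta$-balls centered at the points $u_j-w_n$.
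\end{proof}

\begin{lemma}\label{pair}
If $x\ne y$, then $\displaystyle\lim_{\delta\to0}\,\sup_{t\ge1}\Pp(|\phi_{0,t}(x)-\phi_{0,t}(y)|<\delta)=0$.
\end{lemma}

\begin{proof}
Let $Z=(\phi_{0,1}(x),\phi_{0,1}(y))$. Its derivative with respect to $\tilde V$ in the direction $\vartheta\psi$ is
\[
\int_0^1\vartheta(t)\big(I^x_t\,\psi(\phi_{0,t}(x)),\ I^y_t\,\psi(\phi_{0,t}(y))\big)dt,
\]
where the matrices $I_t^x,I_t^y$ are invertible and continuous in $t$. The values of a divergence free field at two distinct points can be prescribed arbitrarily. So these derivatives span $\R^{2d}$ for every realization.

Fix a countable dense family of directions $\vartheta\psi$. For each choice of $2d$ linearly independent directions, disintegrate the Gaussian law of $\tilde V$ along their span and change variables on the set where the Jacobian is nonzero. These sets cover the probability space. It follows that $Z$ has a conditional density $\varrho$ given $\mathcal G$.

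The set $\{(x',y')\in B_M\times B_M:|\phi_{1,t}(x')-\phi_{1,t}(y')|<\delta\}$ is $\mathcal G$-measurable. By incompressibility its volume is at most $|B_M||B_\delta|$. Hence the probability in the statement is at most
\[
M|B_M||B_\delta|+\Pp\big(\varrho(Z)>M\text{ or }Z\notin B_M\times B_M\big).
\]
Let $\delta\to0$ and then $M\to\infty$.
\end{proof}

\section{The environment process and the two-particle problem}\label{s4}

\subsection{The environment process and the corrector}

Write $X^x_t=\phi_{0,t}(x)$ and $\eta^x_t=\tau_{X^x_t}V_t$. We quote the following from \cite[Sections 4.1 and 4.3, Proposition 5.2]{GKR}.

\begin{proposition}\label{gkr}
For each $x$, the process $\eta^x_t$ is stationary and Markov, with invariant law $\pi$. Its semigroup satisfies $\|Q_tF-\pi F\|_2\le e^{-\alpha_*t}\|F\|_2$. There are correctors $\chi=(\chi_1,\dots,\chi_d)$ in $L^2(\pi)$, with Malliavin derivatives $\mathcal D\chi_i\in L^2(\pi;H)$, such that
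\begin{equation}\label{dec}
X^x_t=x+\chi(\eta^x_0)-\chi(\eta^x_t)+M^x_t .
\end{equation}
The $M^x$ are continuous square integrable $\F_t$-martingales, and
\begin{equation}\label{br}
\frac{d}{dt}\langle M^x_i,M^y_j\rangle_t=2\big\langle A\,\tau_{-X^x_t}\mathcal D\chi_i(\eta^x_t),\ \tau_{-X^y_t}\mathcal D\chi_j(\eta^y_t)\big\rangle_H .
\end{equation}
Moreover, $T^{-1/2}\sup_{t\le T}|\chi(\eta^x_t)|\to0$ in probability.
\end{proposition}

Let $\Sigma_{ij}=2\int\langle A\mathcal D\chi_i,\mathcal D\chi_j\rangle_H\,d\pi$. This matrix is positive definite. Otherwise $e\cdot\chi$ would be constant for some $e\neq0$, and \eqref{dec} would make $e\cdot X^x_t$ constant. That is impossible, since $e\cdot V(0,x)$ has positive variance.

\begin{lemma}\label{hypQ}
The bounds \eqref{hyp} and \eqref{hyp2} hold with $Q_t$ in place of $P_t$.
\end{lemma}

\begin{proof}
Only the second bound in \eqref{hyp} needs proof. Let $\delta=t/n$. Let $T_\delta w$ be the field $w$ as seen from a particle that starts at the origin and follows the frozen field $w$ for time $\delta$. Since $w$ is divergence free, $T_\delta$ preserves $\pi$ \cite{PS}.

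Replace $V_s$ by $V_{j\delta}$ on each interval $[j\delta,(j+1)\delta)$. At the times $j\delta$, the environment seen from the resulting trajectory is a Markov chain with transition operator $F\mapsto(P_\delta F)\circ T_\delta$. By \eqref{hyp}, the $n$-th power of this operator is a contraction from $L^p$ to $L^q$, where $q-1=(p-1)e^{2\alpha_*t}$. As $n\to\infty$, the trajectory converges almost surely to $X^0$. Fatou's lemma gives the bound for bounded continuous $F$, and the general case follows by density.
\end{proof}

\subsection{Independence of particles with selected starting points}

From now on $\ell$ is a large real parameter, and
\[
t_\ell=\ell^{1/10},\qquad r_\ell=\ell^{2/5}.
\]
For deterministic starting points, the convergence below is the content of \cite[Theorem 5.1]{GKR}. Steps 3 and 4 follow the proof given there.

\begin{theorem}\label{two}
Let $x=x_\ell$ and $y=y_\ell$ be arbitrary $\F_0$-measurable points of $B_\ell$ with $|x-y|=\sqrt\ell$. Put $\Delta^x=X^x_\ell-x$ and $\Delta^y=X^y_\ell-y$. As $\ell\to\infty$, the pair $\ell^{-1/2}(\Delta^x,\Delta^y)$ converges in law to two independent $N(0,\Sigma)$ vectors. In addition, $\E\min(|\Delta^x|,\Lambda\ell)^2\le C\ell$, and the same holds for $y$.
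\end{theorem}

\begin{proof}
\emph{Step 1: rounding.} The event $\{J_\ell(B_{\ell+1})<\Lambda\ell\}$ has probability at least $1-Ce^{-c\ell}$. On this event, Gronwall's inequality shows that trajectories which start in $B_{\ell+1}$ at distance at most $\sqrt d\,e^{-2\Lambda\ell}$ stay within distance $1$ up to time $\ell$. We may therefore assume that $x$ and $y$ take values in the finite set
\[
\mathbb L=e^{-2\Lambda\ell}\Z^d\cap B_{\ell+1},\qquad |\mathbb L|\le e^{C\ell},
\]
and that $|x-y|=\sqrt\ell+o(1)$. In particular, \eqref{dec} and \eqref{br} apply to the random points $x,y$.

\emph{Step 2: loss of the bias.} Let $q=e^{\alpha_*t_\ell}$, so that $|\mathbb L|^{1/q}\to1$. By Lemma~\ref{hypQ},
\[
|\E F(\eta^x_{t_\ell})-\pi F|\le\E\max_{z\in\mathbb L}|Q_{t_\ell}F(\tau_zV_0)-\pi F|\le|\mathbb L|^{1/q}e^{-\alpha_*t_\ell/2}\|F\|_2 .
\]
Thus the law of the path $(\eta^x_{t_\ell+t})_{t\ge0}$ is within $2e^{-\alpha_*t_\ell/2}$ of the stationary law in total variation. The same is true for $y$. We make no claim about their joint law.

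By Lemma~\ref{speed}, both particles move by at most $r_\ell$ before time $t_\ell$, except with probability $C\ell^de^{-c\ell^{7/10}}$. The later displacement is a functional of the environment path. Under the stationary law its second moment is $O(\ell)$, by \eqref{dec}. This proves the moment bound.

For $s\in[0,1]$, set $N^x_s=\ell^{-1/2}(M^x_{t_\ell+\ell s}-M^x_{t_\ell})$, and define $N^y$ in the same way. The total variation bound, Proposition~\ref{gkr} and the ergodic theorem show that, in probability and uniformly in $s$,
\begin{equation}\label{marg}
\ell^{-1/2}(X^x_{t_\ell+\ell s}-x)-N^x_s\to0,\qquad \langle N^x\rangle_s\to s\Sigma .
\end{equation}
The same holds for $y$.

\emph{Step 3: the cross variation.} We claim that, for each $\delta>0$,
\begin{equation}\label{far}
\int_0^1 1\big\{|X^x_{t_\ell+\ell s}-X^y_{t_\ell+\ell s}|\ge\delta\sqrt\ell\big\}\,\big|d\langle N^x_i,N^y_j\rangle_s\big|\to0\quad\text{in probability.}
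\end{equation}
Given $\eps>0$, write $\mathcal D\chi_i=\Phi_i+\Psi_i$, where $\Phi_i$ takes values in a compact set $\mathcal C\subset H$ and $\|\Psi_i\|_{L^2(\pi;H)}\le\eps$. By the Riemann--Lebesgue lemma and compactness,
\[
\lim_{|z|\to\infty}\ \sup_{\varphi,\varphi'\in\mathcal C}|\langle A\tau_z\varphi,\varphi'\rangle_H|=0 .
\]
So the part of \eqref{br} that involves only $\Phi_i$ and $\Phi_j$ contributes $o(1)$ to \eqref{far}. By the Cauchy--Schwarz inequality, the other parts are bounded by products of square roots of time averages, each involving one particle only. By Step 2 and the ergodic theorem, their sum is at most $C\eps$ with probability tending to one. This proves \eqref{far}.

\emph{Step 4: conclusion.} Let $\zeta=\ell^{-1/2}(y-x)$. Stop when $|\zeta+N^y_s-N^x_s|$ first reaches $\delta\in(0,1/2)$, and from then on continue $N^x$ and $N^y$ with two independent Brownian motions of covariance $\Sigma$. By \eqref{marg} and \eqref{far}, the brackets of the modified pair converge to those of two independent Brownian motions. The martingale central limit theorem \cite[Theorem 7.1.4]{EK} gives convergence in law of the modified pair. Any joint limit with $\zeta$ is a local martingale in a filtration for which the limit of $\zeta$ is known at time zero. By L\'evy's characterization, the limiting Brownian motions are independent of it.

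The probability of stopping before time $1$ is thus asymptotically bounded by the probability that a Brownian motion of covariance $2\Sigma$, started on the unit sphere, hits $B_\delta$ by time $1$. Since $d\ge2$, this tends to zero with $\delta$, uniformly in the starting point. The theorem now follows from \eqref{marg}.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s5}

\subsection{The guaranteed gain}

Let $\mathscr K_\ell$ be the class of continua that meet $B_{r_\ell}$ and have diameter greater than $\ell$. For a unit vector $e$, put
\[
G_\ell(K,e)=\max\{e\cdot x:\ x\in\phi_{0,\ell}(K)\cap B_{2\Lambda\ell}\},
\]
with the value $-2\Lambda\ell$ if the intersection is empty. Define
\[
g_e(w)=\inf_{K\in\mathscr K_\ell}\E[G_\ell(K,e)\mid V_0=w],\qquad g(\ell,e)=\int g_e\,d\pi .
\]
These quantities are bounded by $2\Lambda\ell$ in absolute value and are $2\Lambda\ell$-Lipschitz in $e$. Since $G_\ell$ is upper semicontinuous in $K$, the infimum can be restricted to a countable dense subset of $\mathscr K_\ell$. So $g_e$ is measurable, and $g(\ell,e)$ is the infimum of $\E G_\ell(K,e)$ over countably valued, $V_0$-measurable $K\in\mathscr K_\ell$.

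\begin{proposition}\label{gain}
For all large $\ell$ and all unit vectors $e$, we have $g(\ell,e)\ge c\sqrt\ell$.
\end{proposition}

\begin{proof}
Let $K\in\mathscr K_\ell$ be as above. Choose $x\in K\cap B_{r_\ell}$ and, using connectedness, $y\in K$ with $|x-y|=\sqrt\ell$. Outside an event of probability $Ce^{-c\ell}$, both displacements are less than $\Lambda\ell$ and
\[
G_\ell(K,e)\ge-r_\ell+\max\big(e\cdot\Delta^x,\ e\cdot\Delta^y-\sqrt\ell\big).
\]
Consider any sequence of such sets with $\ell\to\infty$ and with directions $e_\ell\to e$. By Theorem~\ref{two},
\[
\liminf\ell^{-1/2}\,\E G_\ell(K,e_\ell)\ge\E\max(e\cdot Z,\ e\cdot Z'-1)=\E\big(e\cdot(Z'-Z)-1\big)_+,
\]
where $Z,Z'$ are independent $N(0,\Sigma)$ vectors. The right side is bounded below by a positive constant, uniformly in $e$.
\end{proof}

\subsection{Steering a point of the set}

Set
\[
L=\ell+t_\ell,\qquad \lambda=\ell^{9/20}.
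\]
Let $K$ be an $\F_0$-measurable continuum, and let $x_0\in K$ be $\F_0$-measurable. We construct adapted points $x_n\in K_{nL}$. Each step consists of a waiting period of length $t_\ell$, followed by a period of length $\ell$.

Given $x_n$, let $z_n\in\Z^d$ be a nearest lattice point, and let $e_n$ be any $\F_{nL}$-measurable unit vector. Put $K^{(n)}=K_{nL+t_\ell}-z_n$. If $K^{(n)}\in\mathscr K_\ell$ and $K_{(n+1)L}$ meets $z_n+B_{2\Lambda\ell}$, let $x_{n+1}$ maximize $e_n\cdot x$ over this intersection. Otherwise let $x_{n+1}=\phi_{nL,(n+1)L}(x_n)$. Ties are broken lexicographically.

\begin{proposition}\label{steer}
For every large $\ell$ there are $c,C>0$, depending on $\ell$ but not on $K$, $x_0$ or the $e_n$, with the following property. Fix integers $0\le m<N$, a point $z\in\Z^d$ and $s\ge0$, and put $k=N-m$. Outside an event of probability at most $Ce^{-c(k+s)}$, the conditions $z_m=z$ and $\diam K_t>\ell$ for $t\in[mL,NL)$ imply
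\begin{align}
\sum_{n=m}^{N-1}e_n\cdot(x_{n+1}-x_n)&\ge\sum_{n=m}^{N-1}g(\ell,e_n)-k\lambda-s,\label{st1}\\
\sum_{n=m}^{N-1}\big(|x_{n+1}-x_n|-3\Lambda\ell\big)_+&\le k\lambda+s.\label{st2}
\end{align}
\end{proposition}

\begin{proof}
If $K^{(n)}\in\mathscr K_\ell$, let $\gamma_n=G_\ell(K^{(n)},e_n)$, computed for the field translated by $(nL+t_\ell,z_n)$. Otherwise let $\gamma_n=2\Lambda\ell$. The Markov property, used at time $nL+t_\ell$ and then at time $nL$, gives
\begin{equation}\label{cond}
\E[\gamma_n\mid\F_{nL}]\ge(P_{t_\ell}g_{e_n})(\tau_{z_n}V_{nL}).
\end{equation}
The variables $\tilde\gamma_n=\gamma_n-\E[\gamma_n\mid\F_{nL}]$ are martingale differences bounded by $4\Lambda\ell$.

Let $\mathcal E$ be the union of the three events
\[
\{P_{t_\ell}g_e(V_0)<g(\ell,e)-2\text{ for some }e\},\qquad \{J_{t_\ell}(B_{\sqrt d})\ge r_\ell/2\},\qquad \{J_L(B_{\sqrt d})\ge\Lambda L\}.
\]
For a fixed $e$, Chebyshev's inequality and \eqref{hyp2}, with $q=e^{\alpha_*t_\ell}$, give
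\[
\Pp\big(|P_{t_\ell}g_e(V_0)-g(\ell,e)|>1\big)\le\big(2\Lambda\ell\,e^{-\alpha_*t_\ell/2}\big)^q\le e^{-\ell}.
\]
A net of directions of mesh $1/(4\Lambda\ell)$ then controls the first event. Lemma~\ref{speed} controls the other two. Hence $\Pp(\mathcal E)\le e^{-\ell^{2/3}}$ for large $\ell$.

Set $Y=(J_L(B_{\sqrt d})+9\Lambda\ell)1_{\mathcal E}$ and $\theta=\ell^{-2/5}$. By the Cauchy--Schwarz inequality and Lemma~\ref{speed},
\[
\E e^{8\theta Y}\le1+\exp\big(C\ell^{3/5}-\tfrac12\ell^{2/3}\big)\le2 .
\]
Let $Y_n$ be the translate of $Y$ by $(nL,z_n)$. In both cases of the construction,
\begin{equation}\label{jump}
|x_{n+1}-x_n|\le3\Lambda\ell+Y_n .
\end{equation}
If $\diam K_{nL+t_\ell}>\ell$, we also have
\begin{equation}\label{inc}
e_n\cdot(x_{n+1}-x_n)\ge g(\ell,e_n)+\tilde\gamma_n-2-\sqrt d-Y_n .
\end{equation}
Indeed, if the translate of $\mathcal E$ does not occur, the trajectory of $x_n$ shows that we are in the first case of the construction. Then $e_n\cdot(x_{n+1}-z_n)=\gamma_n$, and \eqref{inc} follows from \eqref{cond}. If it does occur, the left side of \eqref{inc} is at least $6\Lambda\ell-Y_n$, while $g(\ell,e_n)+\tilde\gamma_n\le6\Lambda\ell$.

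By \eqref{jump}, on $\{z_m=z\}$ the sequence $(z_n)_{n\ge m}$ is admissible for Lemma~\ref{peierls}, with $b=1$ and the origin moved to $(mL,z)$. So, except with probability $e^{-k-\theta s/2}$,
\[
\sum_{n=m}^{N-1}Y_n\le\theta^{-1}k\big(C_*\log(2L)+1\big)+s/2\le(k\lambda+s)/2 .
\]
By Azuma's inequality, $\sum_{n=m}^{N-1}\tilde\gamma_n\ge-k-s/2$ except with probability $e^{-c(k+s)}$. Summing \eqref{inc} and \eqref{jump} completes the proof.
\end{proof}

\subsection{Chasing a moving target}

\begin{proposition}\label{chase}
Let $\ell$ be large, and suppose that $v\in\R^d$ satisfies
\begin{equation}\label{vel}
g(\ell,e)\ge Lv\cdot e+10\lambda\quad\text{for all unit vectors }e.
\end{equation}
Then, for every $\F_0$-measurable continuum $K$ and all $T,r\ge1$,
\[
\Pp\big(K\cap B_{T/L}\ne\emptyset,\ \ \diam K_t>\ell\text{ for }t\in[0,T],\ \ \dist(Tv,K_T)>r\big)\le C(e^{-cr}+e^{-cT}).
\]
The constants may depend on $\ell$, but not on $K$, $v$, $T$ or $r$.
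\end{proposition}

\begin{proof}
We may assume that $N=\lfloor T/L\rfloor\ge1$. Note that \eqref{vel} forces $L|v|\le2\Lambda\ell$. Let $x_0$ be a point of $K$ closest to the origin. Put $\rho_n=|nLv-x_n|$, and let $e_n$ point from $x_n$ to $nLv$, with an arbitrary choice if $\rho_n=0$. Write
\[
\Delta_n=x_{n+1}-x_n-Lv,\qquad \kappa_n=(|x_{n+1}-x_n|-3\Lambda\ell)_+ .
\]
Then $\Delta_n$ is the sum of a vector of length at most $5\Lambda\ell$ and one of length at most $\kappa_n$. Hence
\[
\rho_{n+1}\le\rho_n-e_n\cdot\Delta_n+2\kappa_n+\min\Big(\frac{25\Lambda^2\ell^2}{2\rho_n},\,10\Lambda\ell\Big).
\]
The last term is at most $1$ when $\rho_n\ge\rho_*:=13\Lambda^2\ell^2$. Suppose that $\rho_n\ge\rho_*$ for $m<n<N$, and that \eqref{st1} and \eqref{st2} hold. Using \eqref{vel}, we obtain
\begin{equation}\label{rho}
\rho_N\le\rho_m-6\lambda(N-m)+3s+10\Lambda\ell\,1\{\rho_m<\rho_*\}.
\end{equation}

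Suppose first that $\rho_n\ge\rho_*$ for all $n<N$. Since $\rho_0\le N+1$, inequality \eqref{rho} with $m=s=0$ would give $\rho_N<0$. There are $O(N^d)$ possible values of $z_0$, so this case has probability at most $CN^de^{-cN}$.

Otherwise, let $m<N$ be the last index with $\rho_m<\rho_*$. For each $m$ there is a bounded number of possible values of $z_m$. Summing the bound of Proposition~\ref{steer} over $m$ and over these values, we find that $\rho_N\le\rho_*+10\Lambda\ell+3s$ except with probability $Ce^{-cs}$.

It remains to follow $x_N$ for the time $T-NL<L$. For this, apply Lemma~\ref{speed} to the ball of radius $\rho_*+10\Lambda\ell+3s$ around $NLv$, and take $s$ to be a small multiple of $r$.
\end{proof}

Let $\mathcal C_\ell$ be the set of $v$ such that $g(\ell,e)\ge Lv\cdot e+11\lambda$ for all unit vectors $e$.

\begin{corollary}\label{fill}
Let $\ell$ be large. Let $K$ be a continuum such that, almost surely, $\diam K_t>\ell$ for all large $t$. Then, almost surely for all large $t$, every point of $t\,\mathcal C_\ell$ is within $C\log t$ of $K_t$. Here $C$ may depend on $\ell$ but not on $K$.
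\end{corollary}

\begin{proof}
Fix an integer $t_0$ and apply Proposition~\ref{chase} to $K_{t_0}$, with time counted from $t_0$. Take $T=n-t_0$ with $n$ an integer, $r=C\log n$, and $v=y/T$, where $y\in\Z^d$ is within a fixed distance of $n\,\mathcal C_\ell$. For large $n$ all these $v$ satisfy \eqref{vel}, and there are $O(n^d)$ of them. If $C$ is large, the Borel--Cantelli lemma gives the claim at integer times on the event $\{\diam K_t>\ell\text{ for }t\ge t_0\}$. Take the union over $t_0$ and use \eqref{interp}.
\end{proof}

\subsection{Small sets become large}

By Proposition~\ref{gain}, we can fix a large $\ell_1$, with corresponding $L_1$ and $\lambda_1$, such that
\begin{equation}\label{l1}
g(\ell_1,e)\ge20\lambda_1\quad\text{for all unit vectors }e.
\end{equation}

\begin{proposition}\label{start}
For every continuum $K$, almost surely $\diam K_t>\ell_1$ for all large $t$.
\end{proposition}

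\begin{proof}
\emph{Step 1: large sets stay large.} Let $\mathscr L_R$ be the class of continua that contain two points of $B_{3R}$ at distance greater than $R$. Define
\[
U_R(w)=\sup_{K\in\mathscr L_R}\Pp\big(\diam K_t<2\ell_1\text{ for some }t\ge0\mid V_0=w\big).
\]
The event is open in $K$, so the supremum can be restricted to a countable dense set. We claim that $\int U_R\,d\pi\to0$ as $R\to\infty$. It suffices to bound the probability of the event uniformly over countably valued, $V_0$-measurable $K\in\mathscr L_R$.

Let $x_0,x_0'$ be the two points, and let $e$ be the unit vector along $x_0-x_0'$. With $\ell=\ell_1$, steer $x_n$ in the direction $e$ and $x_n'$ in the direction $-e$. Apply Proposition~\ref{steer} with $m=0$ and $s=R/8$, for all $N$ and all possible $z_0,z_0'$. The exceptional events have total probability at most $CR^de^{-cR}$. Outside them, if $\diam K_t>\ell_1$ on $[0,NL_1)$, then \eqref{l1} gives
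\[
e\cdot(x_N-x_N')\ge\tfrac34R+N,\qquad |x_N|,\,|x_N'|\le C_1(N+R).
\]
By Lemma~\ref{speed}, with probability tending to one as $R\to\infty$, the following holds for all $N\ge0$: every point that is in $B_{C_1(N+R)}$ at time $NL_1$ moves by at most $(N+R)/8$ during the next $L_1$ units of time. Induction on $N$ now gives $\diam K_t\ge R/2$ for all $t$. The claim follows.

\emph{Step 2: repeated attempts.} Let $\mathcal S$ be the event in the statement. Fix $\eps>0$ and two distinct points $x,y\in K$. By Lemma~\ref{pair}, there is $\delta\in(0,1)$ such that $\Pp(|X^x_n-X^y_n|<\delta)\le\eps$ for all $n\ge1$. Choose $R\ge1$ with $\pi(U_R>1/2)\le\eps$. Let $\mathcal A$ be a compact family of linear maps of determinant one such that every vector of length $\delta$ is sent to a vector of length $2R$ by one of them. Apply Lemma~\ref{support} with $r=1$, and put
\[
W(w)=\Pp\big(\bar V\in\mathcal M,\ U_R(V_1)\le1/2\mid V_0=w\big).
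\]
Then $\int W\,d\pi\ge1-2\eps$, so $\pi(W<1/2)\le4\eps$. Since $\eta^x_n$ has law $\pi$, the event
\[
\Omega_n=\{|X^x_n-X^y_n|\ge\delta,\ W(\eta^x_n)\ge1/2\}\in\F_n
\]
has probability at least $1-5\eps$.

On $\Omega_n$, the continuum $K_n-X^x_n$ contains the origin and a point of norm $\delta$. Given $\F_n$, the field translated by $(n,X^x_n)$ is the Markov process started at $\eta_n^x$. With conditional probability at least $1/2$, its values at times $0$ and $1$ satisfy the two conditions in the definition of $W$. Given these values, Lemma~\ref{support} shows that $K_{n+1}-X^x_n\in\mathscr L_R$ with probability at least $p$. After that, the diameter stays at least $2\ell_1$ with conditional probability at least $1/2$. Hence
\[
\Pp(\mathcal S\mid\F_n)\ge p/4\quad\text{on }\Omega_n .
\]
By L\'evy's zero--one law, $\mathcal S$ contains $\limsup_n\Omega_n$ up to a null set. Thus $\Pp(\mathcal S)\ge1-5\eps$.
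\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
By Lemma~\ref{speed} and the Borel--Cantelli lemma, $K_t\subset B_{2\Lambda t}$ for all large $t$. By \eqref{l1}, the set $\mathcal C_{\ell_1}$ contains the ball of radius $c_0=9\lambda_1/L_1$. Proposition~\ref{start} and Corollary~\ref{fill} give the remaining assertion.
\end{proof}

\section{Proofs of Theorem \ref{t2} and Corollary \ref{c1}}\label{s6}

Throughout this section $d=2$. We put $c_1=1/(3L_1)$.

\subsection{Past and future continua intersect}

\begin{proposition}\label{cross}
There is a function $\omega(T)$, tending to zero as $T\to\infty$, with the following property. Let $K$ be an $\F_0$-measurable continuum, and let $S$ be a continuum that is measurable with respect to $\sigma(V_t,\,t\ge T)$. Let $E$ be the event that both sets meet $B_{c_1T}$, and that $\phi_{0,t}(K)$ and $\phi_{T,t}(S)$ have diameter greater than $\ell_1$ for all $t\in[0,T]$. Then
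\[
\Pp\big(E,\ \phi_{0,T}(K)\cap S=\emptyset\big)\le\omega(T).
\]
\end{proposition}

\begin{proof}
Let $T'=(T-1)/2$, $K'=\phi_{0,T'}(K)$ and $S'=\phi_{T,T'+1}(S)$. We use the notation of Section~\ref{slab} for the slab $[T',T'+1]$, and write $\phi$ for the flow across it. Both $K'$ and $S'$ are $\mathcal G$-measurable. We have to show that $\phi(K')$ meets $S'$.

Fix $\eps>0$. Apply Proposition~\ref{chase} and its time reversal with $\ell=\ell_1$ and $v=y/T'$. We find $r$ such that, for each fixed $y$ and all large $T$,
\begin{equation}\label{near}
\Pp\big(E,\ \max(\dist(y,K'),\dist(y,S'))>r\big)\le\eps ,
\end{equation}
uniformly in $K$ and $S$.

\emph{A crossing near one point.} Suppose that $K'$ and $S'$ have diameter greater than $2$ and contain points $x$ and $x'$ of $B_r$, respectively. By the boundary bumping theorem \cite[Chapter V]{N}, there are subcontinua $K''\subset x+B_1$ of $K'$ and $S''\subset x'+B_1$ of $S'$ with
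\[
x,\,x+\xi\in K'',\qquad x',\,x'+\xi'\in S'',\qquad |\xi|=|\xi'|=1 .
\]
Use positively oriented orthonormal coordinates in which $x'=0$ and $\xi'=(0,1)$. Then $S''$ lies in the vertical strip $[-1,1]\times\R$ and contains points at heights $0$ and $1$.

Let $f$ be the affine map that sends $x$ to $(-5,1/2)$, and whose linear part is the rotation taking $\xi$ to $(1,0)$ followed by $\operatorname{diag}(10,1/10)$. If $|\phi-f|\le1/100$ on $B_{r+1}$, then $\phi(K'')$ lies in the horizontal strip $\R\times[1/4,3/4]$ and has points on both sides of the vertical strip. Two planar continua that cross each other's strips in this way must intersect. So $\phi(K')\cap S'\ne\emptyset$.

As $x,x',\xi,\xi'$ vary, the maps $f$ form a compact set $\mathcal A$ of affine maps with determinant one. Apply Lemma~\ref{support} to $\mathcal A$, $r+1$ and $\eps$. This gives $\mathcal M$, $p$ and the sets $O_i$.

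\emph{Many points.} Choose $N$ with $(1-p)^{N/2}\le\eps$. By the asymptotic independence noted in Section~\ref{slab} and the portmanteau theorem, we can fix $y_1,\dots,y_N$ so far apart that
\begin{equation}\label{ind}
\Pp\big(\tau_{y_j}\tilde V\notin O_{i_j}\text{ for all }j\in I\big)\le2\eps
\end{equation}
for each of the finitely many choices of $I\subset\{1,\dots,N\}$ with $|I|\ge N/2$ and of indices $i_j$.

Call $j$ usable if $\tau_{y_j}\bar V\in\mathcal M$, and if $K'$ and $S'$ have diameter greater than $2$ and meet $y_j+B_r$. For large $T$, \eqref{near} shows that the probability that $E$ occurs and $j$ is not usable is at most $2\eps$. By Markov's inequality, the probability that $E$ occurs and fewer than $N/2$ indices are usable is at most $4\eps$.

For each usable $j$, the preceding construction and Lemma~\ref{support} give an index $i_j$ such that $\tau_{y_j}\tilde V\in O_{i_j}$ implies $\phi(K')\cap S'\ne\emptyset$. The set of usable $j$ is $\mathcal G$-measurable, and the $i_j$ can be chosen to be so. Since $\tilde V$ is independent of $\mathcal G$, \eqref{ind} bounds the probability in the statement by $6\eps$ for all large $T$.
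\end{proof}

\begin{corollary}\label{dom}
Let $U\subset B_{c_1T}$ be a deterministic compact set, let $s>0$, and let $\zeta$ maximize $e\cdot x$ over $\phi_{T,T+s}(U)$. Let $K$ be an $\F_0$-measurable continuum. Outside an event of probability at most $\omega(T)$, if $K$ meets $B_{c_1T}$ and $\diam K_t>\ell_1$ on $[0,T]$, then $\dist(\zeta,K_{T+s})\le\ell_1$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{cross} with $S=\phi_{T+s,T}(\zeta+B_{\ell_1})$. This set meets $U$. All its images have the area of $B_{\ell_1}$, so their diameters are at least $2\ell_1$.
\end{proof}

\subsection{The shape and the inner bound}

Let $K^*=B_{\ell_1}$. By incompressibility, $\diam K^*_t\ge2\ell_1$ for all $t$. For $e\in\R^2$ define
\[
h_t(e)=\max_{x\in K^*_t}e\cdot x,\qquad h(e)=\limsup_{t\to\infty}\frac{\E h_t(e)}t .
\]
By Lemma~\ref{speed}, the variables $h_t(e)/t$, $t\ge1$, are uniformly integrable. The function $h$ is finite and sublinear. It is even, by the symmetry $V\mapsto-V(t,-x)$. By Theorem~\ref{t1}, $h(e)\ge c_0|e|$. Thus $h$ is the support function of a compact convex set $\B=-\B$ that contains $B_{c_0}$. From now on $|e|=1$.

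\begin{lemma}\label{conv}
We have $h_t(e)/t\to h(e)$ in $L^1$. Moreover, $\liminf_{\ell\to\infty}\min_e\big(g(\ell,e)/\ell-h(e)\big)\ge0$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{gh}
g(\ell,e)\ge\E h_{\ell-\sqrt\ell}(e)-o(\ell).
\end{equation}
Let $K\in\mathscr K_\ell$ be $V_0$-measurable. Apply Corollary~\ref{dom} with $T=\sqrt\ell$, $s=\ell-\sqrt\ell$ and $U=K^*$. For large $\ell$ the set $K$ meets $B_{c_1T}$, because $r_\ell\le c_1T$. It contains two points of $B_\ell$ at distance $\ell/2$. By Lemma~\ref{speed}, with probability $1-o(1)$ we have $\diam K_t>\ell_1$ on $[0,T]$ and $|\zeta|+\ell_1\le2\Lambda\ell$. Hence $G_\ell(K,e)\ge e\cdot\zeta-\ell_1$ with probability $1-o(1)$, uniformly in $K$. Since $e\cdot\zeta$ has the law of $h_s(e)$, uniform integrability gives \eqref{gh}.

Fix $e$ and $\eps>0$. By \eqref{gh} and the definition of $h$, there is a large $\ell$ with $(g(\ell,e)-\lambda)/L\ge h(e)-\eps$. Steer a point of $K^*$ with $e_n=e$. By Theorem~\ref{t1}, almost surely there is $m$ such that $\diam K_t^*>\ell$ for $t\ge mL$. Apply Proposition~\ref{steer} with $s=0$ and the Borel--Cantelli lemma, for each of the countably many pairs $(m,z)$. Together with \eqref{interp}, this gives
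\[
\liminf_{t\to\infty}h_t(e)/t\ge h(e)-\eps\quad\text{a.s.}
\]
As $\eps$ is arbitrary, $\E(h(e)-h_t(e)/t)_+\to0$. Since $\limsup_t\E h_t(e)/t=h(e)$, convergence in $L^1$ follows.

Now \eqref{gh} gives $\liminf_\ell g(\ell,e)/\ell\ge h(e)$ for each $e$. The bound is uniform in $e$, because the functions $g(\ell,\cdot)/\ell$ and $h$ are Lipschitz with constants independent of $\ell$.
\end{proof}

If $v\in(1-\eps)\B$, then $v\cdot e\le h(e)-\eps c_0$ for all $e$. By Lemma~\ref{conv}, $(1-\eps)\B\subset\mathcal C_\ell$ when $\ell$ is large. By Theorem~\ref{t1}, every continuum satisfies the hypothesis of Corollary~\ref{fill} for this $\ell$. This proves the bound on $\dist(y,K_t)$ in Theorem~\ref{t2}.

\subsection{The outer bound}

We prove the following: for each $\eps'>0$ there is $\delta>0$ such that, for every continuum $K$, almost surely
\begin{equation}\label{outer}
K^\delta_t\subset(1+\eps')t\B\quad\text{for all large }t .
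\end{equation}
Since $K_t\subset K_t^\delta$, and $K_t^\delta$ increases with $\delta$, this completes the proofs of both Theorem~\ref{t2} and Corollary~\ref{c1}.

Fix a unit vector $e$ and $\eps\in(0,1)$. In this subsection $L$ is a large parameter, unrelated to $\ell$. For $\delta\in[0,1]$, let $\hat h^\delta$ be the supremum of $e\cdot x(L)$ over the $\delta$-paths that start in $B_{\eps L}$.

Apply Corollary~\ref{dom} with $K=K^*$, $T=\eps L/c_1$, $s=L$ and $U=B_{\eps L}$. Then $e\cdot\zeta$ has the law of $\hat h^0$, and $e\cdot\zeta\le h_{T+L}(e)+\ell_1$ with probability tending to one. Put $C_2=1+c_1^{-1}\max_{|e'|=1}h(e')$. By Lemma~\ref{conv},
\[
\lim_{L\to\infty}\Pp\big(\hat h^0\ge(h(e)+C_2\eps)L\big)=0 .
\]
For fixed $L$, Gronwall's inequality gives $\hat h^\delta\downarrow\hat h^0$ as $\delta\downarrow0$. So we can choose $\delta=\delta(L)\in(0,1]$ in such a way that the event
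\[
\mathcal E=\big\{\hat h^\delta>(h(e)+C_2\eps)L\big\}\cup\big\{J_L(B_{\eps L})\ge\Lambda L\big\}
\]
has probability tending to zero as $L\to\infty$. Set
\[
Y=J_L(B_{\eps L})1_{\mathcal E},\qquad b=\eps L,\qquad \theta=\frac{C_*\log(2/\eps)+1}{\eps L}.
\]
By Lemma~\ref{speed}, every exponential moment of $J_L(B_{\eps L})/L$ is bounded uniformly in large $L$. Hence $\E e^{8\theta Y}\to1$. Fix $L\ge L_0$ so large that $\E e^{8\theta Y}\le2$.

Let $x(\cdot)$ be a $\delta$-path that starts in $K$, and let $bz_n$ be a point of $b\Z^2$ nearest to $x(nL)$. There are finitely many possible values of $z_0$. Up to the choice of origin, the sequence $(z_n)$ is admissible for Lemma~\ref{peierls}. Moreover,
\[
e\cdot\big(x((n+1)L)-x(nL)\big)\le\big(h(e)+(C_2+1)\eps\big)L+Y_{n,z_n}.
\]
Apply Lemma~\ref{peierls} with $s=N$, and then the Borel--Cantelli lemma. Almost surely for all large $N$, the bound $\sum_{n<N}Y_{n,z_n}\le\eps LN$ holds for all such paths simultaneously. With \eqref{interp}, this yields
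\[
\limsup_{t\to\infty}\ \frac1t\sup_{x\in K^\delta_t}e\cdot x\le h(e)+(C_2+2)\eps\quad\text{a.s.}
\]
Finally, since the origin is interior to $\B$, there are $\eps>0$ and finitely many unit vectors $e_j$ such that
\[
\{x:\ e_j\cdot x\le h(e_j)+(C_2+3)\eps\text{ for all }j\}\subset(1+\eps')\B .
\]
Taking the smallest of the corresponding values of $\delta$ proves \eqref{outer}.\qed

\end{document}
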